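\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\def\eps{\varepsilon}
\DeclareMathOperator*{\esssup}{ess\,sup}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\title{The heavy piston limit of the Boltzmann equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
When an insulating piston is released between two gases at different pressures, the laws of thermodynamics do not determine where it stops. We solve this adiabatic piston problem for a heavy piston between two hard sphere gases governed by the Boltzmann equation in a three-dimensional box. The initial pressures and temperatures may be arbitrarily far apart. We construct global solutions, derive the friction law which damps the piston, and compute the final state up to an error of the order of the square root of the mass ratio. We also show that each position inside the range allowed by thermodynamics is selected, in the limit, by exactly one ratio of the two collision cross sections. The proof builds on the method of Flynn and Guo for the massless electron limit.
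\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A rigid, insulating piston divides a closed container into two compartments. Each holds a gas in equilibrium, and the two pressures differ. The piston is released, oscillates, and comes to rest. The \textit{adiabatic piston problem} \cite{Callen} asks for the final state. It appears on Lieb's list of open problems in statistical mechanics \cite{Lieb}. Gruber and Pache \cite{GP} single out two unresolved questions: what damps the piston, and whether its final position can be predicted from fundamental principles.

We consider the problem for dilute gases. The container is the unit cube, the piston has position $X(t)$ and mass $\eps^{-2}$, and the compartments have lengths $\ell_1=X$ and $\ell_2=1-X$. In compartment $j$ we measure $x_1$ from the fixed end wall toward the piston, so that the gas fills $\Omega_j(t)=(0,\ell_j(t))\times(0,1)^2$. Write $x=(x_1,x')$. The mass distributions $F_j(t,x,v)$ and the piston solve
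\begin{equation}\label{eq:BP}
\begin{aligned}
&\{\partial_t+v\cdot\nabla_x\}F_j=\sigma_jQ(F_j,F_j)\quad\text{in }\Omega_j(t)\times\mathbf R^3,\quad j\in\{1,2\},\\
&\ddot X=\eps^2(P_1-P_2),\qquad P_j=\iint (v_1-\dot\ell_j)^2F_j(t,\ell_j,x',v)\,dx'dv.
\end{aligned}
\end{equation}
All walls reflect specularly. At the piston, this means that $F_j$ is invariant under $v_1\mapsto2\dot\ell_j-v_1$. The constant $\sigma_j>0$ is proportional to the collision cross section per unit mass, and
\[
Q(f,h)(v)=\iint_{\mathbf R^3\times\mathbf S^2}|(v-v_*)\cdot n|\{f(v_*')h(v')-f(v_*)h(v)\}\,dv_*dn,
\]
where $v'=v-((v-v_*)\cdot n)n$ and $v_*'=v+v_*-v'$. The masses $N_j$ and the energy $E$ are conserved:
\begin{equation}\label{eq:cons}
N_j=\iint F_j\,dxdv,\qquad E=\frac{\dot X^2}{2\eps^2}+\sum_j\iint\frac{|v|^2}{2}F_j\,dxdv.
\end{equation}

Let $\mu_\theta(v)=(2\pi\theta)^{-3/2}e^{-|v|^2/2\theta}$ and $\mu=\mu_1$. The Maxwellians $F_j=\frac{N_j}{\ell_j}\mu_{\theta_j}$ form a steady state whenever their pressures $p_j=N_j\theta_j/\ell_j$ agree. Conservation of energy fixes the common pressure to be $p_\infty=\frac23E$, but it leaves $X$ \textit{arbitrary}. The second law does not close the gap. The entropy of gas $j$ is an increasing function of $\ell_jp_j^{3/5}$, and neither entropy may decrease. With the subscript ``$in$'' marking initial values, this only confines the final position to the interval with endpoints
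\begin{equation}\label{eq:range}
X_{\min}=X_{in}\Big(\frac{p_{1,in}}{p_\infty}\Big)^{3/5},\qquad X_{\max}=1-(1-X_{in})\Big(\frac{p_{2,in}}{p_\infty}\Big)^{3/5}.
\end{equation}
The answer must therefore come from the dynamics. Gruber \cite{Gruber} argued on phenomenological grounds that it depends on the friction in the two gases. Malek Mansour, Garcia and Baras \cite{MGB} formally reduced the Navier-Stokes equations to a damped equation for the piston.

For gases \textit{without collisions}, Chernov, Lebowitz and Sinai \cite{CLS} derived the motion of the piston on an interval in which each particle hits it at most twice. Neishtadt and Sinai \cite{NS} and Wright \cite{Wright} treated a heavy piston and finitely many particles for times of order $\eps^{-1}$. On that scale, the motion is periodic and shows no damping. At the fluid level, Feireisl, M\'acha, Ne\v casov\'a and Tucsnak \cite{FMNT} proved global existence and stabilization to an equilibrium for the one-dimensional Navier-Stokes-Fourier system.

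For the Boltzmann equation, prescribed boundary motions were studied by Duan and Zhang \cite{DZ} (small oscillations of a diffusely reflecting plate) and by Yin and Zhao \cite{YZ} (an expanding ball). The closest work is the recent paper of Chang, Duan and Liu \cite{CDL}, on global existence and asymptotic stability for a one-dimensional gas coupled to a piston by Newton's law. In the adiabatic piston problem, the data are far from every equilibrium and the equilibria form a continuum, so stability alone cannot locate the final state. To our knowledge, that state has not been identified rigorously in a kinetic model with collisions.

Our starting point is an analogy with plasmas. Flynn and Guo \cite{FG} showed that light electrons follow heavy ions quasi-statically, through a Maxwellian whose temperature is set by an energy balance. Here the gas takes the place of the electrons, and the piston that of the ions. We carry this description to the next order in $\eps$, where irreversibility appears, and justify it \textit{for all time}.

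\subsection{The rescaled system}
Given a solution of \eqref{eq:BP}, define
\begin{equation}\label{eq:theta}
\theta_j=\frac1{3N_j}\iint\Big|v-\frac{x_1}{\ell_j}\dot\ell_j\mathbf e_1\Big|^2F_j\,dxdv,\quad p_j=\frac{N_j\theta_j}{\ell_j},\quad z_j=\ell_jp_j^{3/5},\quad U=\frac{\dot X}{\eps}.
\end{equation}
We call $(X,U,z)$, with $z=(z_1,z_2)$, the \textit{macroscopic state}, and regard $\theta_j$ and $p_j$ as functions of it. We also set
\[
Z=z_1+z_2,\qquad W(X,z)=\frac32\sum_jz_j^{5/3}\ell_j^{-2/3}=\frac32\sum_jN_j\theta_j,\qquad H=\frac{U^2}2+W.
\]
Note that $\partial_XW=p_2-p_1$. In each compartment, omitting the index $j$, we rescale
\begin{equation}\label{eq:rescale}
y=\Big(\frac{x_1}{\ell},x'\Big),\qquad\xi=\frac{v-y_1\dot\ell\,\mathbf e_1}{\sqrt\theta},\qquad F(t,x,v)=\frac{N}{\ell\theta^{3/2}}G(t,y,\xi).
\end{equation}
By reflection, $G$ extends to $\mathbf T^3=(\mathbf R/2\mathbf Z)^3$, on which we normalize $dy$ to have mass one. As shown in Section \ref{sec:rescale}, it solves
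\begin{equation}\label{eq:G}
\mathcal TG:=\partial_tG+D\xi\cdot\nabla_yG-\nabla_\xi\cdot(bG)=\kappa Q(G,G),\qquad b=A\xi+\gamma\varsigma(y_1)\mathbf e_1.
\end{equation}
Here $\varsigma$ is the $2$-periodic sawtooth equal to $y_1$ on $(-1,1)$, and with $a=\dot\ell/\ell$,
\begin{equation}\label{eq:coef}
D=\sqrt\theta\,\mathrm{diag}(\ell^{-1},1,1),\quad\kappa=\frac{\sigma N\sqrt\theta}{\ell},\quad A=\frac{\dot\theta}{2\theta}I+a\,\mathbf e_1\otimes\mathbf e_1,\quad\gamma=\frac{\ddot\ell}{\sqrt\theta}.
\end{equation}

Let $\mathcal Lg=Q(\mu,g)+Q(g,\mu)$ and $B(\xi)=\xi_1^2-|\xi|^2/3$. Define $\chi\in L^2(\mu^{-1}d\xi)$ and the constant $\omega>0$ by
\begin{equation}\label{eq:chi}
\mathcal L\chi=B\mu,\qquad\int(1,\xi,|\xi|^2)\chi\,d\xi=0,\qquad\omega=-\int B\chi\,d\xi.
\end{equation}
Then $\frac34\omega\sqrt{\theta_j}/\sigma_j$ is the Chapman-Enskog viscosity of gas $j$. We will show that the macroscopic state approximately solves the \textit{piston equation}
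\begin{equation}\label{eq:piston}
\dot X=\eps U,\qquad\dot U=\eps(p_1-p_2)-\eps^2(\Gamma_1+\Gamma_2)U,\qquad\dot z_j=\eps^2\phi_j,
\end{equation}
where
\[
\Gamma_j=\frac{\omega\sqrt{\theta_j}}{\sigma_j\ell_j},\qquad\phi_j=k_jz_j^{1/6}\ell_j^{-2/3}U^2,\qquad k_j=\frac{2\omega}{5\sigma_j\sqrt{N_j}}.
\]
The piston oscillates in the potential $W$ on the time scale $\eps^{-1}$, while $z$ evolves in the slow time $\tau=\eps^2t$. Averaging over one oscillation leads to
\begin{equation}\label{eq:avg}
\frac{d\bar z_j}{d\tau}=k_j\bar z_j^{1/6}\,\frac{\int\ell_j^{-2/3}\{2E-2W(X,\bar z)\}^{1/2}\,dX}{\int\{2E-2W(X,\bar z)\}^{-1/2}\,dX},\qquad\bar z(0)=z_{in},
\end{equation}
with both integrals taken over $\{X:W(X,\bar z)<E\}$. By Lemma \ref{lem:avg}, this planar system has a global solution, which converges. The predicted final position is
\begin{equation}\label{eq:Xinf}
X_\infty=\lim_{\tau\to\infty}\frac{\bar z_1(\tau)}{\bar z_1(\tau)+\bar z_2(\tau)}.
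\end{equation}

\subsection{Main result}
We write $\|f\|_m$ for the $L^\infty$ norm of $\langle v\rangle^mf$ (or $\langle\xi\rangle^mf$) over phase space, where $\langle v\rangle=(1+|v|^2)^{1/2}$, and $L^\infty_m$ for the corresponding space.

A \textit{solution} on $[0,T]$ consists of $X\in W^{2,\infty}([0,T];(0,1))$ and $0\le F_j\in L^\infty_tL^\infty_{10}$, such that $F_j$ solves the Boltzmann equation in distributions, its traces satisfy the initial and boundary conditions, and Newton's law holds for a.e. $t$. Such an $F_j$ is Lipschitz along almost every free trajectory. It therefore has bounded traces, for which Green's formula holds (cf. \cite{CIP}). We always take the representative that is weak-$*$ continuous in time. A \textit{global} solution is a solution on every $[0,T]$.

\begin{theorem}\label{thm:main}
Fix $N_j,\sigma_j,\theta_{j,in}>0$ and $X_{in}\in(0,1)$ with $p_{1,in}\ne p_{2,in}$. There are positive constants $\delta$, $\bar\eps$ and $C$, depending only on these parameters, with the following properties. Let $0<\eps\le\bar\eps$, $X(0)=X_{in}$, $\dot X(0)=0$, and let $F_{j,in}\ge0$ satisfy
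\begin{equation}\label{eq:data}
\iint(1,|v|^2)F_{j,in}\,dxdv=N_j(1,3\theta_{j,in}),\qquad\Big\|F_{j,in}-\frac{N_j}{\ell_{j,in}}\mu_{\theta_{j,in}}\Big\|_{10}\le\delta.
\end{equation}

\noindent(i) The system \eqref{eq:BP} has a global solution. Every global solution satisfies, for a.e. $t\ge0$,
\begin{gather}
\Big\|F_j-\frac{N_j}{\ell_j}\mu_{\theta_j}\Big\|_{10}\le C(\delta e^{-t/C}+\eps e^{-\eps^2t/C}),\label{eq:m1}\\
|P_j-p_j+\Gamma_j\dot\ell_j|\le C(e^{-t/C}+\eps^2e^{-\eps^2t/C}),\label{eq:m2}\\
C^{-1}e^{-C\eps^2t}\le|U|+|p_1-p_2|\le Ce^{-\eps^2t/C}.\label{eq:m3}
\end{gather}

\noindent(ii) For every global solution, the limit $X^\eps_\infty=\lim_{t\to\infty}X(t)$ exists, and
\begin{gather}
|X(t)-X_\infty^\eps|+|p_j(t)-p_\infty|\le Ce^{-\eps^2t/C},\label{eq:m4}\\
\sup_{t\ge0}|z(t)-\bar z(\eps^2t)|+|X^\eps_\infty-X_\infty|\le C\eps.\label{eq:m5}
\end{gather}
The final temperatures are $p_\infty X^\eps_\infty/N_1$ and $p_\infty(1-X^\eps_\infty)/N_2$.

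\noindent(iii) The number $X_\infty$ depends on $(\sigma_1,\sigma_2)$ only through $\sigma_1/\sigma_2$. As a function of this ratio, it is a continuous, strictly decreasing bijection from $(0,\infty)$ onto $(X_{\min},X_{\max})$.
\end{theorem}

\begin{remark}\rm
The cross sections enter neither the equation of state nor the entropy. By (ii) and (iii), no principle formulated in terms of equilibrium thermodynamic quantities can predict the final state, or even improve the bounds \eqref{eq:range}. Note also that the friction in \eqref{eq:m2} is the Navier-Stokes viscous stress, although the Knudsen number is not assumed small.
\end{remark}

\begin{remark}\rm
We do not prove uniqueness, which is why the estimates are established for every solution. We also take \eqref{eq:BP} as given, and do not derive it from particle dynamics. With finitely many molecules, fluctuations of the piston are expected to equalize the temperatures in a second, far slower stage \cite{GPL}. These fluctuations are absent at the level of the Boltzmann equation.
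\end{remark}

\subsection{Methodology and outline}
We take three ideas from \cite{FG}. The velocity of the light component is rescaled. The solution is compared with a Maxwellian whose temperature is computed from the solution itself, in the manner of their ``intermediary quantities''; in our setting, \eqref{eq:theta} removes the neutral energy mode exactly. Finally, no velocity derivative of the solution is ever estimated.

The theorem of \cite{FG} covers a short interval on the time scale of the heavy component. On that scale the piston loses no energy. The final state is decided by the next order, accumulated over about $\eps^{-1}$ large oscillations. To reach $t=\infty$, we bound every error outside an initial layer by the current \textit{amplitude} of the oscillation, so that the errors decay along with the motion.

A second difficulty is that the inertial force in \eqref{eq:G} jumps at the piston and changes sign in time. We therefore avoid spatial derivatives too, and work in $L^\infty_{10}$. The polynomial weight is compatible with the dilation $A\xi\cdot\nabla_\xi$. The force is not a bounded perturbation in this space. Even so, we show that linear decay persists, by combining a mixing estimate for non-grazing trajectories with velocity averaging. This uses the splitting method of \cite{Caflisch,AEP,GMM} and the iterated Duhamel argument of \cite{Vidav,Guo}. The corrector $\chi$ also appears in the theory of collision-dominated homoenergetic flows \cite{JNV}, and our treatment of \eqref{eq:piston} is a version of one-frequency averaging \cite{SVM}.

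Section \ref{sec:formal} derives \eqref{eq:G} and, formally, \eqref{eq:piston}. Section \ref{sec:prelim} collects bounds on the collision and transport operators and proves local existence. Section \ref{sec:piston} treats the piston, assuming \eqref{eq:piston} up to suitable errors. Section \ref{sec:gas} treats the gas and bounds these errors. Section \ref{sec:proof} closes the bootstrap.

\section{Formal analysis}\label{sec:formal}

\subsection{Rescaling of the system}\label{sec:rescale}
The identities of this subsection are exact. Let $\theta(t)$ first be any positive Lipschitz function. Along a free trajectory, the variables \eqref{eq:rescale} obey
\[
\dot y=D\xi,\qquad\dot\xi=-\frac{\dot\theta}{2\theta}\xi-\frac{\dot y_1\dot\ell+y_1\ddot\ell}{\sqrt\theta}\mathbf e_1=-A\xi-\gamma y_1\mathbf e_1.
\]
Since $F\,dxdv=NG\,dyd\xi$ and the collision kernel is homogeneous of degree one, \eqref{eq:G} holds for $y\in(0,1)^3$. The boundary conditions become specular reflection on a fixed cube.

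Let $R_i$ reverse the $i$th coordinate, and extend $G$ by $G(R_iy,R_i\xi)=G(y,\xi)$. Specular reflection says precisely that the traces of the extension agree across each face. The boundary value problem is thus equivalent to \eqref{eq:G} on $\mathbf T^3$ with this symmetry.

Set $\mathcal P(t,y_1)=\iint\xi_1^2G\,dy'd\xi$, so that $P=\frac{N\theta}{\ell}\mathcal P(t,1)$. Green's formula on the cube, with multiplier $\xi_1(1-(1-y_1)/h)_+$, shows that $\frac1h\int_{1-h}^1\mathcal P\,dy_1\to\mathcal P(\cdot,1)$ weak-$*$ in $L^\infty_t$ as $h\to0$. Hence, for every $\Psi(t,\xi)\in L^\infty_tL^\infty_6$,
\begin{equation}\label{eq:trace}
\Big|\mathcal P(t,1)-\int\xi_1^2\Psi\,d\xi\Big|\le C\|G(t)-\Psi(t)\|_6\quad\text{for a.e. }t.
\end{equation}
The multiplier $y_1\xi_1$ gives the virial identity
\begin{equation}\label{eq:virial}
\Big(\frac d{dt}+A_{11}\Big)\iint\varsigma\xi_1G+\gamma\iint\varsigma^2G=D_{11}\Big(\iint\xi_1^2G-\mathcal P(t,1)\Big).
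\end{equation}

Now choose $\theta$ as in \eqref{eq:theta}. It is positive, and Lipschitz by Green's formula. Write $G=\mu+g$. Let $\Pi g$ be the element of $\mathrm{span}\{\mu,\xi_i\mu,|\xi|^2\mu\}$ with the same moments $\iint(1,\xi,|\xi|^2)g\,dyd\xi$. Conservation of mass, the reflection symmetry and the choice of $\theta$ give
\begin{equation}\label{eq:Pi}
\Pi g(t)=0\quad\text{for all }t.
\end{equation}
Put
\[
\beta=\frac{\dot\theta}{2\theta}+\frac a3=\frac56\frac{\dot z}{z},\qquad\text{so that}\quad A=a\Big(\mathbf e_1\otimes\mathbf e_1-\frac I3\Big)+\beta I.
\]
Then \eqref{eq:G} reads
\begin{equation}\label{eq:g}
\mathcal Tg-\kappa\mathcal Lg=\kappa Q(g,g)+\{-aB+\beta(3-|\xi|^2)-\gamma\varsigma\xi_1\}\mu.
\end{equation}
Since $\iint|\xi|^2G=3$ is constant, \eqref{eq:G} also implies $\iint\xi\cdot b\,G=0$, that is,
\begin{equation}\label{eq:beta}
3\beta=-a\iint Bg-\gamma\iint\varsigma\xi_1g.
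\end{equation}

\subsection{Formal derivation of the piston equation}
We expect $a=O(\eps)$, $\gamma=O(\eps^2)$ and $g=O(\eps)$, hence $\beta=O(\eps^2)$. The leading source in \eqref{eq:g} is then $-aB\mu$. It does not depend on $y$, which suggests $g\approx\frac a\kappa\chi$. As $\int\xi_1^2\chi=-\omega$, we find $P\approx p-p\omega a/\kappa$, and \eqref{eq:beta} gives $3\beta\approx\omega a^2/\kappa$.

From $N\theta=z^{5/3}\ell^{-2/3}$ and $\dot\ell=\pm\eps U$, one checks the exact identities
\begin{equation}\label{eq:id}
p_j\frac{\omega a_j}{\kappa_j}=\Gamma_j\dot\ell_j,\qquad\frac25z_j\frac{\omega a_j^2}{\kappa_j}=\eps^2\phi_j,\qquad\phi_j\,\partial_{z_j}W=\Gamma_jU^2.
\end{equation}
The first two lead to \eqref{eq:piston}. The third says that each gas is heated by the work of its own friction, so that \eqref{eq:piston} conserves $H$.

\section{Preliminaries}\label{sec:prelim}

From now on, constants may depend on the parameters fixed in Theorem \ref{thm:main}. Unless indicated, they do not depend on $\eps$ or on the time interval. The macroscopic state will stay in
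\[
\mathfrak K=\{(X,U,z):\ z_1\ge z_{1,in}/2,\ z_2\ge z_{2,in}/2,\ H\le2E\},
\]
which is a compact subset of $(0,1)\times\mathbf R\times(0,\infty)^2$. Fix $M$ such that $2/M\le D_{ii},\kappa\le M/2$ on $\mathfrak K$, in both compartments.

\subsection{Bounds on the collision operator}
Write $\mathcal L=K-\nu$, where $\nu(\xi)=2\pi\int|\xi-\xi_*|\mu(\xi_*)d\xi_*$. This function is Lipschitz, $\nu\sim\langle\xi\rangle$, and $\nu\ge2\pi|\xi|$. We use the following classical facts; see \cite{CIP,Glassey} for the first and \cite{Ukai,Kawashima} for the second.
\begin{itemize}
\item[(C1)] $\mathcal L$ is self-adjoint and nonpositive on $L^2(\mu^{-1}d\xi)$, with null space $\mathrm{span}\{\mu,\xi_i\mu,|\xi|^2\mu\}$ and a spectral gap. The operator $K$ is bounded on $L^2(\mu^{-1}d\xi)$, on $\mu^{1/2}L^\infty$, and from the former to the latter.
\item[(C2)] On $L^2(\mu^{-1}d\xi)$, one has $\|e^{t(\mathcal L-i\zeta\cdot\xi)}\|\le Ce^{-ct|\zeta|^2/(1+|\zeta|^2)}$ for all $\zeta\in\mathbf R^3$ and $t\ge0$.
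\end{itemize}
By (C1), the definition \eqref{eq:chi} makes sense. Let $Q^+$ be the gain part of $Q$. Bounds like the next ones are known \cite{AEP,GMM}; we include a proof because the constant $\frac23$ matters.

\begin{lemma}\label{lem:Q}
Let $w=\langle\xi\rangle^{10}$.

\noindent(i) $\|Q^+(f,h)\|_9+\|Q(f,h)\|_9\lesssim\|f\|_6\|h\|_{10}+\|f\|_{10}\|h\|_6$.

\noindent(ii) $2wQ^+(\mu,w^{-1})\le\frac23\nu+C$. Given $R,\alpha>0$, we can write $K=\mathcal A+\mathcal B$, where $\mathcal A$ has a kernel in $C_c^\infty(\mathbf R^6)$ and
\[
w|\mathcal Bg|\le\tfrac23\nu\|g\|_{10}\ \text{ for all }\xi,\qquad w|\mathcal Bg|\le\alpha\|g\|_{10}\ \text{ for }|\xi|\le R.
\]

\noindent(iii) $\|\chi\|_{10}+\|\nabla_\xi\chi\|_{10}<\infty$.
\end{lemma}

\begin{proof}
For hard spheres, the measure defining $Q^+$ is invariant under the exchange of $\xi'$ and $\xi_*'$. In particular, $Q^+$ is symmetric. Carleman's representation reads
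\begin{equation}\label{eq:Carleman}
Q^+(f,h)(\xi)=2\int\frac{h(\xi')}{|\xi-\xi'|}\int_\Sigma f(\xi_*')\,d\Sigma(\xi_*')\,d\xi',
\end{equation}
where $\Sigma$ is the plane through $\xi$ orthogonal to $\xi-\xi'$. Its distance from the origin is $d=|\xi\cdot(\xi-\xi')|/|\xi-\xi'|$. The vectors $\xi$ and $\xi'$ have the same component parallel to $\Sigma$, so $d^2\ge|\xi|^2-|\xi'|^2$. In polar coordinates on $\Sigma$, we find for $L\ge0$ that
\begin{equation}\label{eq:plane}
\int_{\Sigma\cap\{|\xi_*'|\ge L\}}w^{-1}d\Sigma=\frac\pi4\langle\max\{d,L\}\rangle^{-8}.
\end{equation}

For (i), the loss term is at most $C\langle\xi\rangle\|f\|_6|h|$. In the gain term, one of $|\xi'|$, $|\xi_*'|$ is at least $|\xi|/\sqrt2$, and by symmetry it suffices to treat the second case. There we combine \eqref{eq:plane} with $\int|h(\xi')||\xi-\xi'|^{-1}d\xi'\lesssim\langle\xi\rangle^{-1}\|h\|_6$.

For (ii), \eqref{eq:Carleman} shows that $K$ has the kernel
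\[
\mathsf k(\xi,\xi')=\frac{4}{\sqrt{2\pi}}\frac{e^{-d^2/2}}{|\xi-\xi'|}-2\pi|\xi-\xi'|\mu(\xi),
\]
whose first term is the kernel of $2Q^+(\mu,\cdot)$. By symmetry and \eqref{eq:plane},
\[
2Q^+(\mu,w^{-1})=\pi\int\frac{\mu(\xi')}{|\xi-\xi'|}\langle d\rangle^{-8}d\xi'\le(\pi+o(1))|\xi|^{-9}\quad\text{as }|\xi|\to\infty,
\]
as one sees by splitting the integral at $|\xi'|=|\xi|^{1/2}$. This proves the first claim. It also gives $w\int|\mathsf k|w^{-1}d\xi'\le(\frac12+o(1))\nu$, which is at most $\frac23\nu$ for $|\xi|\ge R$ once we enlarge $R$.

Let $\mathcal A$ have kernel $\psi\mathsf k$, where $0\le\psi\le1$ is smooth, compactly supported off the diagonal, and equal to one on $\{|\xi|\le R,\,|\xi'|\le R',\,|\xi-\xi'|\ge1/R'\}$. As $R'\to\infty$, $\int(1-\psi)|\mathsf k|w^{-1}d\xi'\to0$ uniformly for $|\xi|\le R$. This proves (ii).

For (iii), we have $\nu\chi=K\chi-B\mu$, so $|\chi|\lesssim\mu^{1/2}$ by (C1). Moreover,
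\[
|\nabla_\xi\mathsf k|\lesssim\langle\xi\rangle^2(1+|\xi-\xi'|^{-2})e^{-d^2/2}+\langle\xi\rangle^2\langle\xi'\rangle\mu(\xi),
\]
and $e^{-d^2/2}\mu^{1/2}(\xi')\lesssim e^{-(|\xi|^2+|\xi'|^2)/8}$. Hence $\nabla_\xi K\chi$, and with it $\nabla_\xi\chi$, has Gaussian decay.
\end{proof}

\subsection{The transport operator}
Consider $\mathcal T$ as in \eqref{eq:G}, with general time-dependent coefficients, where $D$ and $A$ are diagonal and $D,\kappa$ are Lipschitz. We call the coefficients \textit{$\eta$-slow} if
\[
M^{-1}\le D_{ii},\kappa\le M,\qquad|\dot D|+|\dot\kappa|+|A|+|\gamma|\le\eta.
\]

For bounded coefficients, the field $(D\xi,-b)$ belongs to $L^\infty_tBV_{loc}$, grows at most linearly, and has bounded divergence. By Ambrosio's theorem \cite{Ambrosio,AC}, such a field has a regular Lagrangian flow, and bounded solutions of its transport equation are unique and given by the method of characteristics. We denote the flow by $(Y,V)(s)=(Y,V)(s;t,y,\xi)$. It is invertible up to null sets, and for a.e. $(y,\xi)$ it solves
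\begin{equation}\label{eq:char}
\dot Y=DV,\qquad\dot V=-AV-\gamma\varsigma(Y_1)\mathbf e_1,\qquad(Y,V)(t)=(y,\xi).
\end{equation}
Consequently, for $g(0)\in L^\infty_{10}$ and $J\in L^\infty_tL^\infty_9$, the equation $\mathcal Tg+\kappa\nu g=J$ has exactly one solution in $L^\infty_tL^\infty_{10}$. It is given by
\begin{equation}\label{eq:Duhamel}
wg(t,y,\xi)=e^{-\int_0^t\tilde\nu}(wg)(0,Y(0),V(0))+\int_0^te^{-\int_s^t\tilde\nu}(wJ)(s,Y(s),V(s))\,ds,
\end{equation}
where $\tilde\nu=\kappa\nu-\mathrm{tr}A+b\cdot\nabla_\xi\ln w$ is evaluated along the trajectory.

For $\eta$-slow coefficients, $\tilde\nu=\kappa\nu+O(\eta)$. We fix $\eta_0,\lambda_0\in(0,1)$ such that $\tilde\nu-\lambda_0\ge\frac89\kappa\nu$ whenever $\eta\le\eta_0$, and write
\[
[g]_{T,\lambda}=\esssup_{0\le t\le T}e^{\lambda t}\|g(t)\|_{10}.
\]
All solutions of linear equations below are taken in $L^\infty([0,T];L^\infty_{10})$.

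\begin{lemma}\label{lem:transport}
Let the coefficients be $\eta_0$-slow, and $0\le\lambda\le\lambda_0$.

\noindent(i) If $\mathcal Tg+\kappa\nu g=J_1+J_2$, then
\begin{equation}\label{eq:basic}
[g]_{T,\lambda}\le\|g(0)\|_{10}+\frac98\Big[\frac{J_1}{\kappa\nu}\Big]_{T,\lambda}+\int_0^Te^{\lambda s}\|J_2(s)\|_{10}\,ds.
\end{equation}
In particular, a term $\kappa\mathcal Bh$ in $J_1$ contributes at most $\frac34[h]_{T,\lambda}$.

\noindent(ii) If $\mathcal Tg-\kappa\mathcal Lg=S$, then $\|g(t)\|_{10}\le Ce^{Ct}(\|g(0)\|_{10}+\esssup_{[0,t]}\|S\|_9)$.

\noindent(iii) Let $\mathcal T_n$ have $\eta_0$-slow coefficients, and let $g_n$ and $\mathcal T_ng_n$ be bounded in $L^\infty$. For each $\psi\in C_c(\mathbf R^3)$, the sequence $\int g_n\psi\,d\xi$ is relatively compact in $L^1((0,T)\times\mathbf T^3)$.
\end{lemma}

\begin{proof}
Part (i) follows from \eqref{eq:Duhamel} and $\int_0^t(\tilde\nu-\lambda)e^{-\int_s^t(\tilde\nu-\lambda)}ds\le1$. For (ii), take $\lambda=0$, $J_1=\kappa\mathcal Bg+S$ and $J_2=\kappa\mathcal Ag$, absorb the $\mathcal B$ term, and apply Gr\"onwall's inequality.

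For (iii), we use the averaging lemma of DiPerna and Lions \cite{DL}: if $\{\partial_t+v\cdot\nabla_y\}f=f_0+\nabla_v\cdot f_1$ with $f,f_0,f_1$ bounded in $L^2_{loc}$, then the averages of $f$ against a function in $C_c^\infty(\mathbf R^3_v)$ are bounded in $H^{1/4}_{loc}$. As $\dot D_n$ is bounded, this applies to $f_n(t,y,v)=g_n(t,y,D_n(t)^{-1}v)$. Along a subsequence, the transformed weights $\psi(D_n^{-1}v)/\det D_n$ converge uniformly to a continuous, compactly supported function of $(t,v)$. We conclude by approximating this function uniformly by finite sums of smooth products $\psi_1(t)\psi_2(v)$.
\end{proof}

\subsection{Local existence}

\begin{lemma}\label{lem:local}
There are $t_0,\delta_0,\eps_0>0$ such that the following holds for $\eps\le\eps_0$. If nonnegative data with masses $N_j$ satisfy $(X,U,z)\in\mathfrak K$ and $\|g_j\|_{10}\le\delta_0$ for both $j$, then \eqref{eq:BP} has a solution on $[0,t_0]$ with these data.
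\end{lemma}

\begin{proof}
Let $t_0\le1$, $L=4\max_{\mathfrak K}(p_1+p_2)$, and let $\mathfrak B$ be the closed ball of radius $L$ in $L^\infty(0,t_0)$. It is convex, and compact and metrizable in the weak-$*$ topology. Given $\mathsf f\in\mathfrak B$, define $X$ from its initial data and $\ddot X=\eps^2\mathsf f$. In this proof only, we use \eqref{eq:rescale} with $\theta_j$ frozen at its initial value. For small $\eps$, the coefficients are $C\eps$-slow.

\medskip\noindent\textbf{Step 1 (prescribed piston):} The equation for $g$ is
\[
\mathcal Tg+\kappa\nu g=\kappa\mathcal Bg+\kappa Q(g,g)+\nabla_\xi\cdot(b\mu)+\kappa\mathcal Ag.
\]
Consider the map that inserts a given function on the right and solves for the one on the left. By \eqref{eq:basic} and Lemma \ref{lem:Q}, its Lipschitz constant on $\{[g]_{t_0,0}\le\varrho\}$ is at most $\frac34+C(\varrho+t_0)$. The image of zero has norm at most $\delta_0+C\eps$. Choose $\varrho$ and $t_0$ so that the first number is at most $\frac78$, and then $\delta_0$ and $\eps_0$ so that the second is at most $\varrho/8$. We obtain a unique solution in this ball. By uniqueness, it has the reflection symmetry.

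To see that $G=\mu+g\ge0$, write $\mathcal TG+\kappa\nu_GG=\kappa Q^+(G,G)$, where $\nu_G=2\pi|\cdot|*_\xi G\ge(1-C\varrho)\nu$. Let $G_\pm$ be the positive and negative parts of $G$. Since $G_+\le\mu+|g|$, Lemma \ref{lem:Q} gives
\[
wQ^+(G,G)\ge-2wQ^+(G_+,G_-)\ge-\{(\tfrac23+C\varrho)\nu+C\}\|G_-\|_{10}.
\]
Integrating along trajectories, we get $[G_-]_{t_0,0}\le\{\frac34+C(\varrho+t_0)\}[G_-]_{t_0,0}$. Hence $G_-=0$ if $\varrho$ and $t_0$ were chosen small enough.

\medskip\noindent\textbf{Step 2 (Newton's law):} For small $\varrho$ and $\eps$, \eqref{eq:trace} shows that $\mathsf f\mapsto P_1-P_2$ maps $\mathfrak B$ into itself. By the Schauder-Tychonoff theorem, it remains to prove that this map is weak-$*$ continuous.

Let $\mathsf f_n\rightharpoonup\mathsf f$. Then $D_n,\kappa_n,A_n$ converge uniformly, and $\gamma_n\rightharpoonup\gamma$. The equation makes $G_n$ equicontinuous in time for the weak-$*$ topology, so along a subsequence $G_n(t)\rightharpoonup G(t)$ uniformly in $t$. For a test function $\psi$, the integrals $\iint\varsigma G_n\partial_{\xi_1}\psi$ converge uniformly in $t$. We can therefore pass to the limit in their product with $\gamma_n$.

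Next, for $\psi\in C_c^\infty(\mathbf R^3)$, the quantity $\int Q(G_n,G_n)\psi\,d\xi$ is the integral of $G_n(\xi)G_n(\xi_*)$ against a continuous function of at most linear growth. Approximating that function by finite sums of products and using Lemma \ref{lem:transport}(iii), we pass to the limit here as well. Thus $G$ is the solution from Step 1 associated with $\mathsf f$. Finally, \eqref{eq:virial} shows that the pressures converge in distributions, hence weak-$*$.
\end{proof}

\section{Estimates on the piston}\label{sec:piston}

\subsection{The averaged equation}
We have $\partial_X^2W>0$, and $W\to\infty$ as $X\to0$ or $1$. The minimum of $W(\cdot,z)$ is $\frac32Z^{5/3}$, attained at $X=z_1/Z$. By Taylor's formula,
\[
q=\mathrm{sgn}(X-z_1/Z)\,(2W-3Z^{5/3})^{1/2}
\]
is smooth, $\varpi:=\partial_Xq>0$, and $q(\cdot,z)$ maps $(0,1)$ onto $\mathbf R$. Define the amplitude $\rho$, the phase $\varphi$, and the energy of oscillation $\mathcal E$ by
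\[
q=\rho\sin\varphi,\qquad U=\rho\cos\varphi,\qquad\mathcal E=\tfrac12\rho^2=H-\tfrac32Z^{5/3}.
\]
Since $p_1-p_2=-\varpi q$, we have on $\mathfrak K$ that
\begin{equation}\label{eq:rho}
|U|+|p_1-p_2|\sim\rho,\qquad|X-z_1/Z|+|p_j-Z^{5/3}|\lesssim\rho.
\end{equation}

At fixed $(\rho,z)$, define $\Theta=(\Theta_1,\Theta_2)$ and $\Lambda$ by
\[
\Theta_j=2k_jz_j^{1/6}\,\frac{\int_0^{2\pi}\ell_j^{-2/3}\cos^2\varphi\ \varpi^{-1}d\varphi}{\int_0^{2\pi}\varpi^{-1}d\varphi},\qquad\Lambda=\frac52Z^{2/3}(\Theta_1+\Theta_2).
\]
These are positive, smooth functions of $(\rho,z)\in\mathbf R\times(0,\infty)^2$. The substitution $\varphi\mapsto\varphi+\pi$ shows that they are even in $\rho$. They are therefore locally Lipschitz in $(\mathcal E,z)\in[0,\infty)\times(0,\infty)^2$, and we use these variables.

By construction, $\mathcal E\Theta_j$ is the mean of $\phi_j$ for the measure $\varpi^{-1}d\varphi=|dX/U|$. Hence \eqref{eq:avg} is equivalent to
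\begin{equation}\label{eq:avg2}
\frac{d\bar z}{d\tau}=\bar{\mathcal E}\,\Theta(\bar{\mathcal E},\bar z),\qquad\frac{d\bar{\mathcal E}}{d\tau}=-\bar{\mathcal E}\,\Lambda(\bar{\mathcal E},\bar z),\qquad\bar{\mathcal E}+\frac32\bar Z^{5/3}=E,
\end{equation}
where $\bar Z=\bar z_1+\bar z_2$. The last relation is preserved by the first two. Note that $\bar{\mathcal E}(0)>0$, because $p_{1,in}\ne p_{2,in}$.

\begin{lemma}\label{lem:avg}
The solution of \eqref{eq:avg2} is global, each $\bar z_j$ increases to a finite limit, and $0<\bar{\mathcal E}\lesssim e^{-\tau/C}$. Moreover, part (iii) of Theorem \ref{thm:main} holds.
\end{lemma}

\begin{proof}
Let $Z_\infty=p_\infty^{3/5}$. As $\bar{\mathcal E}$ stays positive, both $\bar z_j$ increase, and $\bar z$ remains in the compact triangle $\{z_j\ge z_{j,in},\ Z\le Z_\infty\}$. There $\Lambda$ is bounded below. This proves the first sentence, and shows that $\bar Z$ increases to $Z_\infty$.

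Write $\Theta_j=\Theta_j^\circ/\sigma_j$, where $\Theta_j^\circ$ is independent of $(\sigma_1,\sigma_2)$. Using $Z\in[Z_{in},Z_\infty]$ as the independent variable, we have
\[
\frac{d\bar z_1}{dZ}=\frac{\Theta_1^\circ}{\Theta_1^\circ+(\sigma_1/\sigma_2)\Theta_2^\circ},\qquad X_\infty=\frac{\bar z_1|_{Z=Z_\infty}}{Z_\infty},
\]
with $\Theta_j^\circ$ evaluated at $\mathcal E=E-\frac32Z^{5/3}$ and $z=(\bar z_1,Z-\bar z_1)$. On the triangle, the right-hand side of this scalar equation is Lipschitz. It is continuous and strictly decreasing in $\sigma_1/\sigma_2$. By continuous dependence and the comparison principle, the same is true of $X_\infty$.

The right-hand side tends uniformly to $0$ as $\sigma_1/\sigma_2\to\infty$, and to $1$ as $\sigma_1/\sigma_2\to0$. The corresponding limits of $X_\infty$ are $z_{1,in}/Z_\infty=X_{\min}$ and $1-z_{2,in}/Z_\infty=X_{\max}$.
\end{proof}

\subsection{Error estimate for the piston}

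\begin{proposition}\label{prop:piston}
Fix $\lambda,C_0>0$. Let $(X,U,z):[0,T]\to\mathfrak K$ be a Lipschitz path starting at $(X_{in},0,z_{in})$, with $\dot X=\eps U$ and
\begin{equation}\label{eq:approx}
\begin{aligned}
|\dot U-\eps(p_1-p_2)+\eps^2(\Gamma_1+\Gamma_2)U|&\le C_0(\eps e^{-\lambda t}+\eps^3\rho),\\
|\dot z_j-\eps^2\phi_j|&\le C_0(\eps e^{-\lambda t}+\eps^3\rho^2).
\end{aligned}
\end{equation}
If $\eps$ is small enough, then on $[0,T]$,
\begin{gather}
e^{-C\eps^2t}\lesssim\rho(t)\lesssim e^{-\eps^2t/C},\label{eq:decay}\\
|H(t)-E|+|z(t)-\bar z(\eps^2t)|\lesssim\eps.\label{eq:close}
\end{gather}
The constants and the threshold for $\eps$ may depend on $\lambda$ and $C_0$, but not on $T$.
\end{proposition}

\begin{proof}
Write $\mathscr R=\eps e^{-\lambda t}+\eps^3\rho^2$. The third identity in \eqref{eq:id} and \eqref{eq:approx} give
\begin{equation}\label{eq:Hdot}
\dot H=O(\mathscr R),\qquad\dot{\mathcal E}=-\tfrac52Z^{2/3}\dot Z+O(\mathscr R).
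\end{equation}
They also give
\begin{equation}\label{eq:fast}
|\dot q-\eps\varpi U|+|\dot U+\eps\varpi q|+|\dot z|\lesssim\eps^2\rho+\eps e^{-\lambda t}.
\end{equation}

\medskip\noindent\textbf{Step 1 (removing the oscillation):} At fixed $(\rho,z)$, let
\[
\Xi_j=\int_0^\varphi(\phi_j-\mathcal E\Theta_j)\varpi^{-1}d\varphi'.
\]
This is $\rho^2$ times a smooth function of $(\rho,\varphi,z)$ which is $2\pi$-periodic in $\varphi$. It is therefore $C^1$ in $(q,U,z)$, including at $\rho=0$, with $|\Xi|\lesssim\rho^2$ and $|\nabla_{q,U,z}\Xi|\lesssim\rho$. Since $U\partial_q-q\partial_U=\partial_\varphi$, \eqref{eq:fast} implies
\[
\eps\frac{d}{dt}\Xi_j=\eps^2(\phi_j-\mathcal E\Theta_j)+O(\mathscr R).
\]
Now set
\[
\hat z=z-\eps\Xi,\qquad\hat{\mathcal E}=\mathcal E+\tfrac52\eps Z^{2/3}(\Xi_1+\Xi_2).
\]
Then $|\hat z-z|+|\hat{\mathcal E}-\mathcal E|\lesssim\eps\mathcal E$, and in particular $\hat{\mathcal E}\sim\rho^2$. Using \eqref{eq:approx}, \eqref{eq:Hdot} and the Lipschitz continuity of $\Theta$ and $\Lambda$, we obtain
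\begin{equation}\label{eq:hat}
\frac{d\hat z}{dt}=\eps^2\hat{\mathcal E}\,\Theta(\hat{\mathcal E},\hat z)+O(\mathscr R),\qquad\frac{d\hat{\mathcal E}}{dt}=-\eps^2\hat{\mathcal E}\,\Lambda(\hat{\mathcal E},\hat z)+O(\mathscr R).
\end{equation}

\medskip\noindent\textbf{Step 2 (damping):} We have $\Lambda\sim1$ and $\eps^3\rho^2\lesssim\eps^3\hat{\mathcal E}$. For small $\eps$, it follows that
\[
-C\eps^2\hat{\mathcal E}-C\eps e^{-\lambda t}\le\frac{d\hat{\mathcal E}}{dt}\le-\frac{\eps^2}{C}\hat{\mathcal E}+C\eps e^{-\lambda t}.
\]
As $\hat{\mathcal E}(0)\sim1$, integration gives \eqref{eq:decay}. Consequently $\int_0^T\mathscr R\,dt\lesssim\eps$, and \eqref{eq:Hdot} yields $|H-E|\lesssim\eps$.

\medskip\noindent\textbf{Step 3 (comparison):} Evaluate the barred quantities at $\tau=\eps^2t$, and let $d_1=|\hat z-\bar z|$, $d_2=|\hat{\mathcal E}-\bar{\mathcal E}|$. Subtracting \eqref{eq:avg2} from \eqref{eq:hat},
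\begin{align*}
\dot d_1&\le C\eps^2d_2+C\eps^2\bar{\mathcal E}(d_1+d_2)+C\mathscr R,\\
\dot d_2&\le-C^{-1}\eps^2d_2+C\eps^2\bar{\mathcal E}(d_1+d_2)+C\mathscr R.
\end{align*}
Thus $\mathscr Y=d_1+C^2d_2$ satisfies $\dot{\mathscr Y}\le C'(\eps^2\bar{\mathcal E}\mathscr Y+\mathscr R)$ and $\mathscr Y(0)\lesssim\eps$. By Lemma \ref{lem:avg}, $\int_0^\infty\eps^2\bar{\mathcal E}\,dt\lesssim1$. Gr\"onwall's inequality gives $\mathscr Y\lesssim\eps$, which completes the proof of \eqref{eq:close}.
\end{proof}

\section{Estimates on the gas distribution}\label{sec:gas}

\subsection{Stability of the Maxwellian}
We now show that the gas follows the Maxwellian with temperature \eqref{eq:theta}, with errors controlled by $\rho$. Let $\mathscr N=\|g_1\|_{10}+\|g_2\|_{10}$.

\begin{proposition}\label{prop:gas}
There are positive constants $\delta_1\le1$, $\eps_1$, $\lambda$ and $C_0$ with the following property. Let $\eps\le\eps_1$, and consider a solution on $[0,T]$ such that $\dot X(0)=0$, $\mathscr N(0)\le1$, and
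\begin{equation}\label{eq:boot}
(X,U,z)\in\mathfrak K,\qquad\|g_1\|_6+\|g_2\|_6\le\delta_1\qquad\text{on }[0,T].
\end{equation}
Then, on $[0,T]$,
\begin{equation}\label{eq:N}
\mathscr N\le C_0\{(\mathscr N(0)+\eps)e^{-\lambda t}+\eps\rho\}.
\end{equation}
Moreover, for a.e. $t\in[0,T]$, we have \eqref{eq:approx} and
\begin{equation}\label{eq:P}
|P_j-p_j+\Gamma_j\dot\ell_j|\le C_0(e^{-\lambda t}+\eps^2\rho).
\end{equation}
\end{proposition}

The proof is given in Section \ref{sec:gasproof}. It rests on a decay estimate for the linear equation
\begin{equation}\label{eq:lin}
\mathcal Tg-\kappa\mathcal Lg=S.
\end{equation}

\subsection{Preliminary estimates}
We begin with a piston at rest.

\begin{lemma}\label{lem:frozen}
There is $\lambda_1\in(0,\lambda_0]$ such that the following holds. If $g$ solves \eqref{eq:lin} with $0$-slow coefficients, $S=0$ and $\Pi g(0)=0$, then
\[
\|g(t)\|_{L^1_{y,\xi}}\lesssim e^{-2\lambda_1t}\|g(0)\|_{10}.
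\]
\end{lemma}

\begin{proof}
Here $D$ and $\kappa$ are constant, and $b=0$. Let $\mathcal S(t)$ be the solution semigroup on $L^2(\mu^{-1}dyd\xi)$. On the Fourier mode $e^{i\pi m\cdot y}$, $m\in\mathbf Z^3$, its generator is $\kappa(\mathcal L-i\zeta\cdot\xi)$ with $\zeta=\pi Dm/\kappa$. Using (C1) for $m=0$ and (C2) otherwise, we get $\|(I-\Pi)\mathcal S(t)\|\lesssim e^{-t/C}$, with constants depending only on $M$.

Fix a splitting $K=\mathcal A+\mathcal B$. By \eqref{eq:basic} and the contraction principle, there is a solution of $\mathcal Tg^\flat+\kappa\nu g^\flat=\kappa\mathcal Bg^\flat$ with $g^\flat(0)=g(0)$, and
\[
\|g^\flat(t)\|_{10}\le4e^{-\lambda_0t}\|g(0)\|_{10}.
\]
The function $\mathcal Ag^\flat$ is bounded and compactly supported in $\xi$, so we may define
\[
g^\sharp(t)=\int_0^t\mathcal S(t-s)\kappa\mathcal Ag^\flat(s)\,ds.
\]
By (C1), the Duhamel series for $\mathcal S$ in powers of $K$ also converges in $\mu^{1/2}L^\infty$. Hence $g^\flat+g^\sharp$ is a solution in $L^\infty_tL^\infty_{10}$, and it equals $g$ by Lemma \ref{lem:transport}(ii). The conservation laws give $\Pi g(t)=0$. Thus $g=(I-\Pi)g^\flat+(I-\Pi)g^\sharp$, and both terms decay exponentially in $L^1_{y,\xi}$.
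\end{proof}

Next, we show that the discontinuous force does not focus non-grazing trajectories. It is essential that the constant in \eqref{eq:mix} does not depend on $T$.

\begin{lemma}\label{lem:mix}
Let $T,R\ge1$ and $\alpha\in(0,1)$. Suppose the coefficients are $\eta$-slow, with $\eta$ small enough depending on $(M,T,R,\alpha)$. Then for $0\le s\le t-\alpha$, $t\le T$, a.e. $y$, and every Borel function $u\ge0$ on $\mathbf T^3$,
\begin{equation}\label{eq:mix}
\int_{|\xi|\le R,\ |\xi_1|\ge\alpha}u(Y(s;t,y,\xi))\,d\xi\le C_{M,R,\alpha}\int_{\mathbf T^3}u\,dy.
\end{equation}
\end{lemma}

\begin{proof}
The three pairs $(Y_i,V_i)$ in \eqref{eq:char} solve separate equations. We lift $Y_i$ to $\mathbf R$ and assume $\eta T\le\alpha/4$. Variation of constants gives, for $0\le s\le t$,
\[
Y_1(s)=y_1-c(s)\xi_1+\int_s^t\vartheta(s,s')\varsigma(Y_1(s'))\,ds',
\]
where $c$ and $\vartheta$ depend only on the coefficients, and
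\[
\frac{t-s}{2M}\le c(s)\le2M(t-s),\qquad|\vartheta(s,s')|\le2M\eta(t-s).
\]
If $\alpha\le|\xi_1|\le R$, then $\alpha/4\le|V_1|\le3R$ on $[0,t]$. So $Y_1$ is monotone, with speed between $\alpha/4M$ and $3MR$.

Take two such trajectories with the same $y_1$ and with velocities $\xi_1,\tilde\xi_1$, and let $h=\sup_{[0,t]}|Y_1-\tilde Y_1|$. We have $|\varsigma(Y_1)-\varsigma(\tilde Y_1)|\le h$ unless $Y_1$ is within $h$ of an odd integer. By the speed bounds, this happens on a set of times of measure at most $C_{M,T,R,\alpha}h$. Therefore
\[
|Y_1(s)-\tilde Y_1(s)+c(s)(\xi_1-\tilde\xi_1)|\le C_{M,T,R,\alpha}\,\eta(t-s)h.
\]
For small $\eta$, this first gives $h\le4MT|\xi_1-\tilde\xi_1|$. In particular, $Y_1$ is determined by $(y_1,\xi_1)$. Substituting back and decreasing $\eta$ again, we obtain
\[
\frac{t-s}{4M}|\xi_1-\tilde\xi_1|\le|Y_1(s)-\tilde Y_1(s)|\le4M(t-s)|\xi_1-\tilde\xi_1|.
\]

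The image of $d\xi_1$ under $Y_1(s)$ thus has density at most $4M/(t-s)$, and is supported in an interval of length $8MR(t-s)$. Its projection to $\mathbf R/2\mathbf Z$ has density at most $4M/\alpha+16M^2R$ when $t-s\ge\alpha$. The same holds for $Y_2$ and $Y_3$, where $\vartheta=0$ and no lower bound on the velocity is needed. Taking the product gives \eqref{eq:mix}.
\end{proof}

\subsection{Linear decay}
For a function $u\ge0$ of time, and with $\lambda$ as in the next statement, write
\[
u^*(t)=\esssup_{0\le s\le t}e^{-\lambda(t-s)}u(s).
\]

\begin{proposition}\label{prop:lin}
There are $\eta_*,\lambda>0$, depending only on $M$, with the following property. If $g$ solves \eqref{eq:lin} with $\eta_*$-slow coefficients, and $\Pi g(t)=0$ for all $t$, then
\begin{equation}\label{eq:lindecay}
\|g(t)\|_{10}\lesssim e^{-\lambda t}\|g(0)\|_{10}+(\|S\|_9)^*(t).
\end{equation}
\end{proposition}

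\begin{proof}
We abbreviate $[\,\cdot\,]=[\,\cdot\,]_{T,\lambda_1}$.

\medskip\noindent\textbf{Step 1 (an $L^1$--$L^\infty$ estimate):} We claim that there are a constant $C_*$ and an operator $\mathcal A'$ with kernel in $C_c^\infty$, both independent of $T\ge1$, such that
\begin{equation}\label{eq:L1Linf}
[g]\le C_*\Big(\|g(0)\|_{10}+[S/\nu]+\int_0^Te^{\lambda_1s}\|\mathcal A'g(s)\|_{L^1_yL^\infty_\xi}ds\Big)
\end{equation}
whenever $\eta$ is small enough depending on $T$.

Fix a splitting $K=\mathcal A+\mathcal B$, and $R\ge1$ such that the kernel of $\mathcal A$ is supported in the ball of radius $R$. Apply \eqref{eq:basic} with $J_2=0$ and absorb the $\mathcal B$ term. This gives
\begin{equation}\label{eq:first}
[g]\lesssim\|g(0)\|_{10}+[S/\nu]+\esssup_{t\le T,\,y}\ e^{\lambda_1t}\int_{|\xi|\le R}|g(t,y,\xi)|\,d\xi.
\end{equation}
Let $\alpha\in(0,1)$. The slab $|\xi_1|<\alpha$ contributes at most $C\alpha[g]$ to the last term.

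On the rest of the ball we use \eqref{eq:Duhamel} with $J=\kappa Kg+S$. If $\eta T\le\frac14$, the trajectories involved satisfy $|V|\le3R$. Take a second splitting $K=\mathcal A'+\mathcal B'$ from Lemma \ref{lem:Q}, with parameters $(3R,\alpha)$. For $s\ge t-\alpha$ we use $w|Kg|\lesssim\|g\|_{10}$, and for $s\le t-\alpha$ we use $w|\mathcal B'g|\le\alpha\|g\|_{10}$. With $u(s,y)=\sup_\xi|\mathcal A'g(s,y,\xi)|$, we obtain
\[
e^{\lambda_1t}|g(t,y,\xi)|\lesssim\|g(0)\|_{10}+[S/\nu]+\alpha[g]+\int_0^{(t-\alpha)_+}e^{\lambda_1s}u(s,Y(s))\,ds,
\]
with a constant independent of $\alpha$ and $T$. We integrate in $\xi$, apply Lemma \ref{lem:mix}, and insert the result in \eqref{eq:first}. Choosing $\alpha$ small, depending only on $M$, we absorb $\alpha[g]$ and arrive at \eqref{eq:L1Linf}.

\medskip\noindent\textbf{Step 2 (contraction over a fixed time):} We claim that there are $T\ge1$ and $\eta_*\in(0,\eta_0]$ such that, for $\eta_*$-slow coefficients,
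\begin{equation}\label{eq:contract}
\|g(0)\|_{10}\le1,\quad\Pi g(0)=0,\quad\esssup_{[0,T]}\|S\|_9\le\eta_*\quad\Longrightarrow\quad\|g(T)\|_{10}\le\tfrac12.
\end{equation}
Suppose that for a given $T$ no such $\eta_*$ exists. We then have counterexamples $g_n$ with $\eta_n\to0$. By Lemma \ref{lem:transport}(ii), they are bounded in $L^\infty([0,T];L^\infty_{10})$. Along a subsequence, $g_n$ and $g_n(0)$ converge weak-$*$, and $D_n,\kappa_n$ converge uniformly to constants.

The force term is in divergence form, so it disappears in the limit. Hence the limit $g$ satisfies the hypotheses of Lemma \ref{lem:frozen}, with $\|g(0)\|_{10}\le1$. By Lemma \ref{lem:transport}(iii), $\mathcal A'g_n\to\mathcal A'g$ in $L^1_{t,y}$ for each $\xi$. These functions are uniformly Lipschitz in $\xi$, with a common compact support, so the convergence holds in $L^1_{t,y}L^\infty_\xi$. Now \eqref{eq:L1Linf} and Lemma \ref{lem:frozen} imply
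\[
\tfrac12e^{\lambda_1T}\le\limsup_{n\to\infty}[g_n]\le C_*\Big(1+C\int_0^\infty e^{-\lambda_1s}ds\Big).
\]
The right-hand side is independent of $T$. This is impossible for large $T$, and the claim follows.

\medskip\noindent\textbf{Step 3 (iteration):} Since $\Pi g$ vanishes at all times, linearity and \eqref{eq:contract} give
\[
\|g(t+T)\|_{10}\le\frac12\|g(t)\|_{10}+\frac1{2\eta_*}\esssup_{[t,t+T]}\|S\|_9.
\]
We iterate this bound and use Lemma \ref{lem:transport}(ii) on the last incomplete interval. This proves \eqref{eq:lindecay}, with $\lambda$ defined by $e^{\lambda T}=\frac32$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:gas}}\label{sec:gasproof}
We omit the index $j$ in estimates that hold for each compartment.

\medskip\noindent\textbf{Step 1 (first order estimate):} By \eqref{eq:trace}, $|P-p|\lesssim\|g\|_6$. Newton's law, \eqref{eq:rho}, \eqref{eq:beta} and \eqref{eq:boot} then give, in this order,
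\begin{equation}\label{eq:coefbd}
|a|\lesssim\eps\rho,\qquad|\gamma|\lesssim\eps^2(\rho+\min\{\mathscr N,1\}),\qquad|\beta|\lesssim\eps\min\{\mathscr N,1\}.
\end{equation}
The constants do not depend on $\delta_1\le1$. Since $\rho\lesssim1$, the coefficients \eqref{eq:coef} are $C\eps$-slow.

In view of \eqref{eq:Pi}, Proposition \ref{prop:lin} applies to \eqref{eq:g} for small $\eps$. By Lemma \ref{lem:Q}(i), the source there has $L^\infty_9$ norm at most $C(\delta_1+\eps)\mathscr N+C\eps\rho$. Hence
\[
\mathscr N\lesssim\mathscr N(0)e^{-\lambda t}+(\delta_1+\eps)\mathscr N^*+\eps\rho^*.
\]
Because $(u^*)^*\le u^*$, the same bound holds for $\mathscr N^*$, which is finite. We fix $\delta_1$ and take $\eps$ small enough to absorb the middle term. Then
\begin{equation}\label{eq:Nstar}
\mathscr N\lesssim\mathscr N(0)e^{-\lambda t}+\eps\rho^*.
\end{equation}

\medskip\noindent\textbf{Step 2 (slow variation of the amplitude):} We claim that
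\begin{equation}\label{eq:rhostar}
\rho^*(t)\le\max\{\rho(t),e^{-\lambda t}\}.
\end{equation}
Indeed, \eqref{eq:coefbd} and \eqref{eq:Nstar} show that
\[
|\dot\rho|\le|\dot q|+|\dot U|\lesssim\eps(\rho+\mathscr N)\lesssim\eps(\rho^*+e^{-\lambda t}).
\]
Let $f(s)=e^{\lambda s}\rho(s)$, and let $t_1$ maximize $f$ on $[0,t]$, so that $\rho^*(t)=e^{-\lambda t}f(t_1)$. If $f(t_1)\le1$, the claim holds. Otherwise, on $[t_1,t]$ and for small $\eps$,
\[
\dot f\ge\lambda f-C\eps f(t_1)\ge\lambda(f-f(t_1)).
\]
This forces $f(t)\ge f(t_1)$, which proves \eqref{eq:rhostar}. Together with \eqref{eq:Nstar}, it gives \eqref{eq:N}.

\medskip\noindent\textbf{Step 3 (second order estimate):} Let $r=g-\frac a\kappa\chi$. Then $\Pi r=0$ and $r(0)=g(0)$. By \eqref{eq:chi} and \eqref{eq:g}, $r$ solves \eqref{eq:lin} with
\[
S=\kappa Q(g,g)+\{\beta(3-|\xi|^2)-\gamma\varsigma\xi_1\}\mu-\frac d{dt}\Big(\frac a\kappa\Big)\chi+\frac a\kappa\nabla_\xi\cdot(b\chi).
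\]
Note that $\dot a=\gamma\sqrt\theta/\ell-a^2$. Using Lemma \ref{lem:Q}, \eqref{eq:coefbd} and \eqref{eq:N}, we find
\[
\|S\|_9\lesssim\mathscr N^2+\eps\mathscr N+\eps^2\rho\lesssim e^{-\lambda t}+\eps^2\rho.
\]
Proposition \ref{prop:lin} and \eqref{eq:rhostar} now yield
\begin{equation}\label{eq:r}
\|r\|_{10}\lesssim e^{-\lambda t}+\eps^2\rho.
\end{equation}

\medskip\noindent\textbf{Step 4 (the piston equation):} Apply \eqref{eq:trace} with $\Psi=\mu+\frac a\kappa\chi$. By \eqref{eq:id} and \eqref{eq:r}, this gives \eqref{eq:P}. The first line of \eqref{eq:approx} follows, since $\dot U=\eps(P_1-P_2)$ and $\dot\ell_1=-\dot\ell_2=\eps U$.

For the second line, note that $\iint\varsigma\xi_1\chi=0$. So \eqref{eq:beta} gives
\[
\Big|3\beta-\frac{\omega a^2}{\kappa}\Big|\lesssim(|a|+|\gamma|)\|r\|_{10}\lesssim\eps(\rho+e^{-\lambda t})(e^{-\lambda t}+\eps^2\rho)\lesssim\eps e^{-\lambda t}+\eps^3\rho^2.
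\]
We conclude with $\dot z=\frac65z\beta$ and the second identity in \eqref{eq:id}. \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Part (iii) was proved in Lemma \ref{lem:avg}. We prove (i) and (ii) in four steps.

\medskip\noindent\textbf{Step 1 (bootstrap assumptions):} Consider any solution on an interval $[0,T]$ with the given data. By \eqref{eq:data}, its macroscopic state starts at $(X_{in},0,z_{in})$, with $H(0)=E$ and $\mathscr N(0)\lesssim\delta$.

The macroscopic state is continuous in time. So is $\|g_j\|_6$. Indeed, $g_j\in L^\infty_tL^\infty_{10}$ and $\mathcal Tg_j\in L^\infty_tL^\infty_9$, so $\langle\xi\rangle^6g_j$ is Lipschitz along almost every trajectory of \eqref{eq:char}, with a common constant. For small $\delta$, there is therefore a largest $\hat T\in(0,T]$ such that \eqref{eq:boot} holds on $[0,\hat T]$.

\medskip\noindent\textbf{Step 2 (closing the bootstrap):} Propositions \ref{prop:gas} and \ref{prop:piston} apply on $[0,\hat T]$. Since $\bar z_j\ge z_{j,in}$, they give
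\begin{equation}\label{eq:improved}
\mathscr N\le C(\delta+\eps),\qquad H\le E+C\eps,\qquad z_j\ge z_{j,in}-C\eps,
\end{equation}
with $C$ independent of $\hat T$ and of the solution. Choose $\delta$ and $\bar\eps\le\eps_0$ so small that these bounds strictly improve \eqref{eq:boot} and imply $\mathscr N\le\delta_0$. By continuity, $\hat T=T$. Thus the conclusions of both propositions hold for every solution, on its whole interval of definition.

\medskip\noindent\textbf{Step 3 (proof of (i)):} Lemma \ref{lem:local} gives a solution on $[0,t_0]$. By \eqref{eq:improved}, the hypotheses of that lemma hold again at the final time of any solution. We can therefore extend by the fixed time $t_0$ indefinitely, and obtain a global solution.

For every global solution, \eqref{eq:m3} follows from \eqref{eq:rho} and \eqref{eq:decay}, and \eqref{eq:m2} follows from \eqref{eq:P} and \eqref{eq:decay}. Undoing \eqref{eq:rescale}, we have
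\[
\Big\|F_j-\frac{N_j}{\ell_j}\mu_{\theta_j}\Big\|_{10}\lesssim\mathscr N+|\dot\ell_j|\lesssim(\delta+\eps)e^{-\lambda t}+\eps\rho,
\]
which gives \eqref{eq:m1}.

\medskip\noindent\textbf{Step 4 (proof of (ii)):} By \eqref{eq:approx}, $|\dot z|\lesssim\eps^2\rho^2+\eps e^{-\lambda t}$. Hence $z(t)$ converges to a limit $z^\eps_\infty$, with $|z(t)-z_\infty^\eps|\lesssim e^{-\eps^2t/C}$. Let $Z^\eps_\infty$ be the sum of its components. By \eqref{eq:rho},
\[
X(t)\to X^\eps_\infty=z^\eps_{1,\infty}/Z^\eps_\infty,\qquad p_j(t)\to(Z_\infty^\eps)^{5/3},
\]
at the same rate. Letting $t\to\infty$ in \eqref{eq:cons}, with the help of \eqref{eq:m1} and \eqref{eq:m3}, we find $\frac32(Z_\infty^\eps)^{5/3}=E$. This proves \eqref{eq:m4}. The final temperatures follow from $\theta_j=p_j\ell_j/N_j$.

Finally, \eqref{eq:close} holds for all $t\ge0$. Letting $t\to\infty$ there and recalling \eqref{eq:Xinf}, we obtain \eqref{eq:m5}. \qed

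\begin{thebibliography}{99}

\bibitem{Ambrosio} L.~Ambrosio. Transport equation and Cauchy problem for $BV$ vector fields. {\em Invent. Math.}, 158:227--260, 2004.

\bibitem{AC} L.~Ambrosio and G.~Crippa. Continuity equations and ODE flows with non-smooth velocity. {\em Proc. Roy. Soc. Edinburgh Sect. A}, 144:1191--1244, 2014.

\bibitem{AEP} L.~Arkeryd, R.~Esposito, and M.~Pulvirenti. The Boltzmann equation for weakly inhomogeneous data. {\em Comm. Math. Phys.}, 111:393--407, 1987.

\bibitem{Caflisch} R.~E. Caflisch. The fluid dynamic limit of the nonlinear Boltzmann equation. {\em Comm. Pure Appl. Math.}, 33:651--666, 1980.

\bibitem{Callen} H.~B. Callen. {\em Thermodynamics}. Wiley, 1960.

\bibitem{CIP} C.~Cercignani, R.~Illner, and M.~Pulvirenti. {\em The Mathematical Theory of Dilute Gases}. Springer, 1994.

\bibitem{CDL} S.~Chang, R.~Duan, and S.~Liu. On a free boundary problem of the Boltzmann equation. arXiv:2607.24053, 2026.

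\bibitem{CLS} N.~Chernov, J.~L. Lebowitz, and Ya.~Sinai. Dynamics of a massive piston in an ideal gas. {\em Russian Math. Surveys}, 57:1045--1125, 2002.

\bibitem{DL} R.~J. DiPerna and P.-L. Lions. Global weak solutions of Vlasov-Maxwell systems. {\em Comm. Pure Appl. Math.}, 42:729--757, 1989.

\bibitem{DZ} R.~Duan and Z.~Zhang. Solutions to a moving boundary problem on the Boltzmann equation. arXiv:1812.04797, 2018.

\bibitem{FMNT} E.~Feireisl, V.~M\'acha, \v S.~Ne\v casov\'a, and M.~Tucsnak. Analysis of the adiabatic piston problem via methods of continuum mechanics. {\em Ann. Inst. H. Poincar\'e C}, 35:1377--1408, 2018.

\bibitem{FG} P.~Flynn and Y.~Guo. The massless electron limit of the Vlasov-Poisson-Landau system. arXiv:2301.00919, 2023.

\bibitem{Glassey} R.~T. Glassey. {\em The Cauchy Problem in Kinetic Theory}. SIAM, 1996.

\bibitem{Gruber} Ch.~Gruber. Thermodynamics of systems with internal adiabatic constraints: time evolution of the adiabatic piston. {\em Eur. J. Phys.}, 20:259--266, 1999.

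\bibitem{GP} Ch.~Gruber and S.~Pache. The controversial piston in the thermodynamic limit. arXiv:cond-mat/0204220, 2002.

\bibitem{GPL} Ch.~Gruber, S.~Pache, and A.~Lesne. Two-time-scale relaxation towards thermal equilibrium of the enigmatic piston. arXiv:cond-mat/0312339, 2003.

\bibitem{GMM} M.~P. Gualdani, S.~Mischler, and C.~Mouhot. Factorization of non-symmetric operators and exponential $H$-theorem. {\em M\'em. Soc. Math. Fr.}, 153, 2017.

\bibitem{Guo} Y.~Guo. Decay and continuity of the Boltzmann equation in bounded domains. {\em Arch. Ration. Mech. Anal.}, 197:713--809, 2010.

\bibitem{JNV} R.~D. James, A.~Nota, and J.~J.~L. Vel\'azquez. Long-time asymptotics for homoenergetic solutions of the Boltzmann equation: collision-dominated case. {\em J. Nonlinear Sci.}, 29:1943--1973, 2019.

\bibitem{Kawashima} S.~Kawashima. The Boltzmann equation and thirteen moments. {\em Japan J. Appl. Math.}, 7:301--320, 1990.

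\bibitem{Lieb} E.~H. Lieb. Some problems in statistical mechanics that I would like to see solved. {\em Physica A}, 263:491--499, 1999.

\bibitem{MGB} M.~Malek Mansour, A.~L. Garcia, and F.~Baras. Hydrodynamic description of the adiabatic piston. {\em Phys. Rev. E}, 73:016121, 2006.

\bibitem{NS} A.~I. Neishtadt and Ya.~G. Sinai. Adiabatic piston as a dynamical system. {\em J. Stat. Phys.}, 116:815--820, 2004.

\bibitem{SVM} J.~A. Sanders, F.~Verhulst, and J.~Murdock. {\em Averaging Methods in Nonlinear Dynamical Systems}. Springer, second edition, 2007.

\bibitem{Ukai} S.~Ukai. On the existence of global solutions of mixed problem for non-linear Boltzmann equation. {\em Proc. Japan Acad.}, 50:179--184, 1974.

\bibitem{Vidav} I.~Vidav. Spectra of perturbed semigroups with applications to transport theory. {\em J. Math. Anal. Appl.}, 30:264--279, 1970.

\bibitem{Wright} P.~Wright. The periodic oscillation of an adiabatic piston in two or three dimensions. {\em Comm. Math. Phys.}, 275:553--580, 2007.

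\bibitem{YZ} H.~Yin and W.~Zhao. The global existence and large time behavior of smooth compressible fluid in an infinitely expanding ball, III: the 3-D Boltzmann equation. arXiv:1706.01186, 2017.

\end{thebibliography}

\end{document}
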